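\documentclass[prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\stmt}[2]{\par\medskip\noindent\textbf{#1.}\ \emph{#2}\par\medskip}
\newcommand{\pf}{\noindent\emph{Proof.}\ }
\newcommand{\eop}{\hfill$\square$\par\medskip}

\begin{document}

\title{Proof of the Percolation Formula for Freezing into Stripes
from Short-Range Correlated Initial States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that a two-dimensional Ising ferromagnet freezes into stripes
at zero temperature has been predicted to equal a crossing probability of
critical percolation. We prove this for single-spin-flip dynamics on the
square lattice with free boundaries, at every aspect ratio, when the initial
state consists of independent random blocks. The blocks may be as small as a
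power of the logarithm of the system size. The result holds sample by sample:
with probability tending to one, the initial spanning topology determines the
type of the final state.
\end{abstract}
\maketitle

Can one prove that a randomly prepared two-dimensional ferromagnet may never
find its ground state? In zero-temperature simulations about a third of the
samples freeze into straight stripes~\cite{SKR}. Barros, Krapivsky, and Redner
(BKR)~\cite{BKR} identified this fraction with a crossing probability of
critical percolation, equal to $0.3558\ldots$ for a square with free
boundaries. Their argument assumes that the domain mosaic is critical and that
coarsening preserves its topology. The prediction was later extended to tilted
stripes~\cite{OKR} and to critical initial states~\cite{BP}, and the time at
which the topology settles was measured~\cite{BCCP}. The evidence, however,
has remained heuristic and numerical.

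Here we prove the BKR formula for the lattice spin dynamics itself. The
initial state is random, with a correlation length $\ell$ that can be as small
as a power of $\ln L$ in a system of size $L$. The case of bounded $\ell$,
which includes independent spins, is not covered.

\smallskip The proof has two ingredients:

\smallskip\noindent (i) The gap between two well-separated domains obeys a
diffusive maximum principle, with a small error that does not depend on the
shapes of the domains.

\smallskip\noindent (ii) In a critical mosaic, the places where two large
domains come close are sparse, because the four-arm exponent exceeds one. One
can draw long straight lines that miss all of them.

\smallskip
Ingredient (i) alone is not enough. The mosaic has necks of width $\ell$, and
such a neck must outlast a time of order $L^2$, during which interfaces
fluctuate by far more than $\ell$. Together, (i) and (ii) show that all necks
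widen almost like $\sqrt t$, which is faster than the noise can close them.

The closest rigorous result is due to Lacoin, Simenhaus, and
Toninelli~\cite{LST}. They proved that a fixed smooth macroscopic droplet
follows an anisotropic curve-shortening flow, as predicted by
Spohn~\cite{Spohn}. A mosaic with many length scales lies outside that theorem.
Related results derive curvature flow from the Allen-Cahn equation with small
random data~\cite{HLR}, and Cardy's formula for spin automata that freeze at
microscopic scales~\cite{CNS}. We borrow the mapping of lattice staircases to
the exclusion process~\cite{Rost,Spohn,LST}, the idea of a two-point maximum
principle~\cite{Huisken}, and the description of curvature flow by
martingales~\cite{ST}.

Consider first free boundaries, with nearest-neighbor spins on
$\Lambda=\{1,\dots,L\}\times\{1,\dots,\lfloor rL\rfloor\}$ and $r>0$ fixed.
Each site has three Poisson clocks. The \emph{up} and \emph{down} clocks have
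rate $\frac12$ and set the spin to $+$ and to $-$, respectively, unless this
raises the energy. The third has a fixed rate $\nu\ge0$ and flips the spin if
this strictly lowers the energy. Glauber dynamics is $\nu=\frac12$, and
Metropolis dynamics at half speed is $\nu=0$. Ordered configurations that
evolve with the same clocks stay ordered.

To prepare the initial state, tile $\Z^2$ with bricks of width $2\ell$ and
height $\lfloor\sqrt3\,\ell\rfloor$, shifting alternate rows by $\ell$. Give
all the spins of a brick a common sign, chosen by an independent fair coin for
each brick. The bricks form critical site percolation on an asymptotically
equilateral triangular lattice. Distances are measured in the maximum norm
$|\cdot|$, so nonadjacent bricks are more than $\ell$ apart. By duality, either
both signs cross $\Lambda$ horizontally, or both cross vertically, or one sign
crosses in both directions.

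\stmt{Theorem}{There is an absolute constant $C_0$ such that, if
$(\ln L)^{C_0}\le\ell=o(L)$, the following holds with probability tending to
one as $L\to\infty$. The system freezes into horizontal stripes if both signs
initially cross horizontally, and into vertical stripes if both cross
vertically. If one sign crosses in both directions, the system reaches the
ground state of that sign.}

Watts' formula~\cite{Watts}, which is a theorem on the triangular
lattice~\cite{Smirnov,Dubedat}, states that the probability that both signs
cross vertically converges to
\begin{equation}\label{watts}
\mathcal F(r)=\frac{\sqrt3}{2\pi}\,\lambda\;
{}_3F_2\!\left(1,1,\tfrac43;\tfrac53,2;\lambda\right),\qquad
\lambda=\Big(\frac{1-k}{1+k}\Big)^2,\quad r=\frac{2K(k^2)}{K(1-k^2)},
\end{equation}
where $K$ is the complete elliptic integral. The probabilities of freezing into
vertical and horizontal stripes therefore tend to $\mathcal F(r)$ and
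$\mathcal F(1/r)$. For the square their sum is~\cite{Maier}
\begin{equation}
2\mathcal F(1)=\frac12-\frac{\sqrt3}{2\pi}\ln\frac{27}{16}=0.3558\ldots,
\end{equation}
which is the BKR value. We deduce the theorem from one statement.

\stmt{Proposition}{With probability tending to one, if the plus spins initially
cross horizontally, then at some time two adjacent rows are entirely plus.}

The proof does not depend on the orientation of the bricks, so the proposition
also holds for columns and for minus spins. A band of two or more equal rows is
permanent. Once a band exists, a frozen state can be reached row by row, as
follows. If the next row contains a spin of the band's sign, that sign can
spread along the whole row. If it does not, then either this row and the
following one form a new band, or some spin of this row can flip to the band's
sign. Since the state space is finite, the system almost surely freezes with
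every row constant. If plus columns have also appeared, it is in the plus
ground state. If minus rows have appeared, it is striped. This gives the
theorem.

To prove the proposition, turn to minus every brick that meets the top two or
bottom two rows of $\Lambda$. Then extend $\Lambda$ by minus spins to the strip
$S=\{1,\dots,L\}\times\Z$. The outer rows are now frozen, so the dynamics on
$S$ and on $\Lambda$ agree. By monotonicity it suffices to produce plus rows
from this state. The modification destroys the plus crossing with probability
$o(1)$, because $\ell=o(L)$ and the limiting crossing probability is
continuous in the aspect ratio~\cite{Smirnov}. We identify a subset of $S$
with its \emph{unfolding} in $\Z^2$, obtained by repeated reflection in the two
side walls. Unfolding preserves distances between sets.

Throughout, $L$ is large. A probability is \emph{overwhelming} if it is
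$1-O(e^{-c\ln^2L})$ for some $c>0$, so that polynomially many such events hold
simultaneously. We choose $C_0$ last, large enough that each fixed power of
$\ln L$ appearing below is at most $\ell^{0.0001}$.

We now establish ingredient (i). For an integer $\tau\in[\ell,L^{1.999}]$ put
\[
D=\lceil\sqrt\tau\,\ln L\rceil,\qquad \epsilon=2\tau^{1/4}\ln L .
\]
Let $G$ be the position at time $\tau$ of a unit-rate simple random walk on
$\Z$, clipped to $[-D,D]$. We use the diagonal coordinates $\xi=x-y$ and
$\zeta=x+y$, and order points coordinatewise in $(x,y)$. Call an evolving set
$A_s$ \emph{tame} if the following hold for all such $\tau$ and all integer
times $s\le L^3$.

\smallskip\noindent (T1) For $s\le u\le s+\tau$, every site of $A_u$ is within
$10D$ of $A_s$.

\smallskip\noindent (T2) Let $p\in A_{s+\tau}$ and
$Z=A_s\cap(p+[-10D,10D]^2)$. Then
\begin{equation}\label{hull}
\zeta(p)\le \E\,h(\xi(p)+G)+\epsilon,\qquad
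h(\xi)=\max_{q\in Z}\big[\zeta(q)-|\xi-\xi(q)|\big].
\end{equation}
The same holds after reflecting either or both coordinate axes.

\smallskip
The function $h$ is the height of the staircase that bounds
$H=\{z: z\le q\text{ for some }q\in Z\}$. Thus (T2) says that a domain cannot
outrun the heat flow of its local staircase envelope.

\stmt{Lemma 1}{For an Ising evolution in $S$ whose initial spins are constant
above $\Lambda$ and constant below it, the set of minus spins is tame with
overwhelming probability.}

\pf Only polynomially many triples $(s,\tau,p)$ are nontrivial. Fix one, move
$p$ to the origin, and condition on the past. If $(D,D)\in H$ there is nothing
to prove. Otherwise let
\[
U^\infty=\{z: z\ge q\text{ for some site }q\in[-D,D]^2\setminus H\},
\]
and let $g$ be the height function of the complement of $U^\infty$. The droplet
$U=U^\infty\cap[-D,10D]^2$ is disjoint from $A_s$. Three of its corners are
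right angles, and the fourth is the staircase $g$.

Let $U$ evolve by losing convex corners when their down clocks ring and gaining
concave corners when their up clocks ring. We use the true clocks in the copy
$S'$ of the strip that contains the column $x=3D$, and independent auxiliary
clocks elsewhere. The steps of each of the four staircases form a symmetric
exclusion process, in whose stirring construction each step is a simple random
walk. So, with overwhelming probability, the flips spread by at most $D/2$
along the straight sides during the time $\tau$. The four staircases then
evolve independently, and at all times
\begin{equation}\label{fat}
z\in U\ \Longrightarrow\
\begin{cases}
\text{a vertical neighbor of $z$ is in $U$},\\
z+(1,0)\in U\ \text{ if } z_1<8D,\\
z-(1,0)\in U\ \text{ if } z_1\ge 3D .
\end{cases}
\end{equation}

The set $U\cap S'$ remains plus. Indeed, an interior site of $S'$ that lies in
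$U$ can turn minus only if it is a convex corner and its down clock rings. By
\eqref{fat}, a site of $U$ on a wall has two of its three neighbors in
$U\cap S'$, so it cannot flip. A concave corner in $S'$ has two neighbors in
$U\cap S'$, so its up clock sets it to plus. Finally, the image of the origin
in $S'$ is $(x,0)$ with $0\le x\le6D$. By \eqref{fat}, the origin is therefore
plus whenever it belongs to $U$. If $Z$ is empty, then $U$ starts as
$[-D,10D]^2$ and never loses the origin. This gives (T1).

Let $g_u$ be the evolving staircase. Its drift is half the discrete Laplacian
of $g_u$. Hence $\sum_\xi\pi_{\tau-u}(\xi)g_u(\xi)$ is a martingale, where
$\pi$ is the kernel of the random walk. Its jumps are at most $2$, and its
predictable quadratic variation is at most
$2\int_0^\tau\sum_\xi\pi_u(\xi)^2du=O(\sqrt\tau)$. Freedman's
inequality~\cite{Freedman} gives $g_\tau(0)\le\E g(G)+\frac23\epsilon$ with
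overwhelming probability. If $0\in A_{s+\tau}$, then $0\notin U$ and
$g_\tau(0)\ge0$. Thus $\E g(G)\ge-\frac23\epsilon$, which excludes
$g(0)<-D/2$. If $g(0)>D/2$, then $h(0)\ge D/2-2$ and $\E h(G)>0$. In the
remaining case $g=h$ on $[-D/4,D/4]$, so $\E h(G)=\E g(G)+o(1)$. This proves
\eqref{hull}, and the reflected versions are identical.
\eop

Tameness lets us trace a domain backward in time along a martingale. The
domain must first be thickened to $\widehat A=A+[-12D,12D]^2\subset\mathbb R^2$.

\stmt{Lemma 2}{Let $A$ be tame, and let $m=p+v$ with $p\in A_{s+\tau}$ and
$|v|\le12D$. Choose signs $e_1,e_2$ with $e_iv_i\ge0$, and put
$\sigma=e_1e_2$. There is a mean-zero vector $X=X(G)$ with $|X|\le2D$ such that
$m+X$ is within $\epsilon$ of $\widehat A_s$. Moreover $X_1-\sigma X_2=G$, and
both $X_1$ and $-\sigma X_2$ are nondecreasing in $G$.}

\pf Reflecting the axes, and changing the sign of $G$ if needed, we may take
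$e=(1,1)$. Define $X$ by $\xi(X)=G$ and
$\zeta(X)=h(\xi(p)+G)-\E h(\xi(p)+G)$. Since $h$ is $1$-Lipschitz, $X_1$ and
$-X_2$ are nondecreasing and $1$-Lipschitz in $G$, and so $|X|\le2D$. By
\eqref{hull}, $p+X\le q+\frac12(\epsilon,\epsilon)$ for some $q\in Z$. Each
coordinate of $m+X-q=v+(p+X-q)$ therefore lies in $[-12D,12D+\epsilon/2]$.
\eop

The variables $X_1$ and $-\sigma X_2$ have nonnegative covariance and sum $G$.
Hence the matrix $\Sigma=\mathrm{Cov}(X)/\mathrm{Var}(G)$ satisfies
\begin{equation}\label{sigma}
\Sigma\ge0,\qquad \tfrac12\le\tr\Sigma\le1 .
\end{equation}

We measure gaps with $\Psi(V)=(V_1^4+V_2^4)^{1/8}$, which lies between
$|V|^{1/2}$ and $2^{1/8}|V|^{1/2}$. For a time scale $t\in[\ell^2,L^{2.01}]$
set $\tau=\lfloor t^{0.8}\rfloor$ and $w=t^{0.49}$. A function $\rho(m,s)$ is a
\emph{barrier} if it has two properties.

\smallskip\noindent (B1) $\partial_s\rho\le\frac12\tr(\Sigma\nabla^2\rho)$ for
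every $\Sigma$ satisfying \eqref{sigma}.

\smallskip\noindent (B2) Within distance $w$ in space and $w^2$ in time of
$\{\rho>0\}$, we have $|\partial_s^i\nabla^k\rho|\le w^{1/2-2i-k}$ for
$1\le2i+k\le4$, and $\rho|\nabla\rho|\le c_0$. Here $c_0$ is a small absolute
constant.

\stmt{Lemma 3}{Let $A,B$ be tame and let $\rho$ be a barrier on $[s',s'']$,
where $s',s''\le L^3$ are integers and $s''-s'\le t$ is a multiple of $\tau$.
Suppose that $\dist(A_s,B_s)\ge w$ for $s=s',s'+\tau,\dots,s''-\tau$. If
$\Psi(q-p)\ge\rho(p,s')$ for all $p\in A_{s'}$ and $q\in B_{s'}$, then
$\Psi(q-p)\ge\rho(p,s'')-t^{1/5}$ for all $p\in A_{s''}$ and $q\in B_{s''}$.}

\pf Define
\[
\Phi(m,m',s)=\Psi(m'-m)-\rho(m,s),\qquad
I(s)=\min\Big\{0,\ \inf_{\widehat A_s\times\widehat B_s}\Phi(\cdot,\cdot,s)\Big\}.
\]
By (B2), $I(s')\ge-O(Dw^{-1/2})$. Let $s$ be one of the times
$s'+\tau,\dots,s''$. Fix $p\in A_s$ and $p'\in B_s$, and let $(m,m')$ minimize
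$\Phi$ over the two squares of radius $12D$ centered at them. We need only
consider $\Phi<0$, in which case $\rho(m,s)>\Psi(V)$, where $V=m'-m$. By (T1),
$|V|\ge w/2$. Lemma~2 supplies vectors $X,X'$ with signs $e,e'$, and we drive
both with the same $G$. We claim that $Y=X'-X$ satisfies
\begin{equation}\label{concave}
\E\big[Y\cdot\nabla^2\Psi(V)\,Y\big]\le0 .
\end{equation}

Suppose first that $|\partial_i\Psi(V)|>|\nabla\rho|$ for $i=1,2$. The minimum
then lies at corners of the two squares, with
$e_i=-e_i'=\operatorname{sgn}V_i$. Thus $\sigma=\sigma'$ and $Y$ is parallel to
$e$. It remains to check that $\Psi$ is concave along $(1,1)$ for $x,y\ge0$.
This is the inequality $12(x^4+y^4)(x^2+y^2)\le14(x^3+y^3)^2$, which follows
from
\[
(x^4+y^4)(x^2+y^2)-(x^3+y^3)^2=x^2y^2(x-y)^2\le\tfrac1{16}\max(x,y)^6 .
\]

Suppose next that $|\partial_1\Psi|\le|\nabla\rho|$. Then
$\Psi|\partial_1\Psi|\le c_0$, that is, $|V_1|^3\le2c_0\Psi^6$. So $V$ is
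nearly vertical. We have $Y_1=\sigma'X_2'-\sigma X_2$. If $\sigma=\sigma'$,
then $|Y_1|=|Y_2|$. If $\sigma=-\sigma'$, then $|Y_1|=|X_2'+X_2|$, and
$X_2,X_2'$ have nonpositive covariance because they are oppositely monotone in
$G$. Either way $\E Y_1^2\le\E Y_2^2$. Since
$\nabla^2\Psi(0,\pm1)=\mathrm{diag}(0,-\frac14)$, continuity and homogeneity
give \eqref{concave} for small $c_0$. The case
$|\partial_2\Psi|\le|\nabla\rho|$ is the same, with the axes exchanged before
Lemma~2 is applied.

We now expand to second order. The linear terms have mean zero, and
$\mathrm{Var}(G)=\tau-o(1)$. By \eqref{concave}, (B1), and (B2),
\[
\E\,\Phi(m+X,m'+X',s-\tau)\le\Phi(m,m',s)+O(D^3w^{-5/2}).
\]
By Lemma~2, the left side is at least $I(s-\tau)-O(\epsilon w^{-1/2})$. So $I$
decreases by $O(D^3w^{-5/2}+\epsilon w^{-1/2})$ per step. There are at most
$t/\tau$ steps, and hence $I(s'')\ge-O(t^{0.175}\ln^3L)\ge-t^{1/5}$.
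\eop

Take the constant barrier $\rho=\sqrt d$, use induction on $s''$, and apply
(T1) at intermediate times. This gives an avoidance principle.

\stmt{Corollary}{Let $\ell^2\le t\le L^{2.01}$. Two tame sets that are at
distance $d\ge t^{0.495}$ at an integer time $s\le L^2$ remain at distance at
least $d/2$ until time $s+t$.}

We turn to ingredient (ii), which concerns only the initial state. Say that a
square annulus is \emph{doubly crossed} if its intersection with $S$ contains
two minus crossings that are not connected within it. A \emph{corner} is one of
the four points where a wall meets the edge of the modified region. For radii
$\ell\le a<b=o(L)$, with no corner inside the outer square,
\begin{equation}\label{arms}
\mathrm{Prob}(\text{doubly crossed})\le C(a/b)^{6/5}.
\end{equation}
In the bulk, this event forces four alternating arms, whose exponent is
$\frac54$~\cite{SW}. In an annulus centered on a wall, or on the edge of the
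modified region, it forces three half-plane arms, whose exponent is
$2$~\cite{SW}. Now let the center be at a distance $\delta\in(a,b)$ from such a
line. Up to constant factors in the radii, the annulus contains a bulk annulus
$(a,\delta)$ and a disjoint half-annulus $(\delta,b)$. Independence then gives
\eqref{arms}.

Fix a large even integer $M$, and put $R=M^4$ and $n=\lceil3\ln\ln L\rceil$.
Given $b_0\ge\ell$, let $b_j=R^jb_0$, and assume $b_n=o(L)$. Tile the plane by
nested grids of \emph{level-$j$ cells} of side $b_j$. A level-$0$ cell is
\emph{bad} if the annulus with radii $3b_0$ and $b_1$, around the image of its
center in $S$, is doubly crossed. For a level-$(j+1)$ cell, take the concentric
square of side $3b_{j+1}$. Divide it into vertical \emph{bands} of $M$ columns
of level-$j$ cells, and also into horizontal bands of $M$ rows. The cell is bad
if some band contains at least $M/4$ bad level-$j$ cells. Otherwise it is
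\emph{good}, and then every band has two adjacent columns (or rows) with no bad
cell.

\stmt{Lemma 4}{For a suitable absolute constant $M$, with overwhelming
probability every level-$n$ cell that meets $S$ is good.}

\pf For $j\ge1$, the state of a level-$j$ cell depends only on the bricks
within $3b_j$ of the image of its center. Call the cell \emph{regular} if there
is no corner within this distance. Let $p_j$ be the largest probability that a
regular level-$j$ cell is bad.

We bound $p_1$ by a moment estimate of the kind used for cluster
volumes~\cite{Nguyen}. Measure lengths in units of $b_0$. A band folds into $S$
in at most two pieces, each contained in an $M\times3R$ grid. Let $N$ count the
bad cells in one piece. Given $J$ centers in this piece, let
$d_1\le\dots\le d_{J-1}$ be the edge lengths of their minimal spanning tree,
each increased by $1$, and put $d_0=1$. For $0\le i\le J-2$, the $i$ shortest
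edges join the centers into $J-i$ groups. These have diameter at most $Jd_i$
and mutual distance at least $d_{i+1}-1$. Around one center of each group draw
the annulus with radii $10Jd_i$ and $d_{i+1}/10$, if it is nonempty. All these
annuli involve disjoint sets of bricks, and all are doubly crossed if the $J$
cells are bad. By \eqref{arms}, the probability of this is at most
\[
C_J\prod_{i=0}^{J-2}\Big(\frac{d_i}{d_{i+1}}\Big)^{6(J-i)/5}
\le C_J\prod_{i=1}^{J-1}d_i^{-6/5}.
\]
Since $\frac65>1$, the sum of $(1+|z-z'|)^{-6/5}$ over the points $z'$ of the
grid is $O(M^{4/5})$. Summing over trees and positions gives
$\E N^J\le C_JM^{5+4J/5}$. There are $6M^3$ bands, so Markov's inequality gives
$p_1\le C_JM^{8-J/5}$. Here $C_J$ changes from line to line but does not depend
on $M$. Take $J=130$, and then $M$ so large that $(3R)^4p_1\le e^{-1}$.

For $j\ge1$ and large $M$, any $M/4$ level-$j$ cells of a band include two
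regular cells that depend on disjoint sets of bricks. So every level-$(j+1)$
cell is bad with probability at most $(3R)^4p_j^2$. At level $n$ this is at
most $\exp(-2^{n-1})\le\exp(-\frac12\ln^2L)$. Cells deep in the modified region
are good, and only polynomially many others meet $S$.
\eop

We can now combine the two ingredients. Let each minus cluster $A_0$ of the
initial state evolve on its own, with plus spins everywhere else in $S$ and
with the common clocks. Write $A_s$ for its minus set, and put
$t_1=\lfloor L^{1.999}\rfloor$.

\stmt{Lemma 5}{With overwhelming probability, any two distinct clusters satisfy
$\dist(A_s,B_s)\ge s^{0.499}$ at all integer times $s\le t_1$. Moreover, up to
time $t_1$ the minus set of the full system is the union of the sets $A_s$.}

\pf By Lemma~1 we may assume that all the sets $A_s$ are tame. Initially they
are more than $\ell$ apart. The corollary keeps them at least $\ell/2$ apart
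until time $t_0=\ell^{2.002}$, which proves the bound for $s\le t_0$. Now let
$t\in(t_0,t_1]$ be an integer, and assume the bound at all earlier integer
times. We may suppose that $A_t$ and $B_t$ are nonempty.

We first show that $A_0$ and $B_0$ have diameter at least $\sqrt t/4$. A
bounded cluster never leaves its bounding rectangle. Choose $p\in A_t$ in the
unfolding so that the nearest wall is to its left. Let $z$ be the upper right
corner of the copy of the rectangle that contains $p$. Apply (T2) with $s=0$
and $\tau=t$. Every $q\in Z$ satisfies $q\le z$, so
$h(\xi)\le\zeta(z)-|\xi-\xi(z)|$. Therefore
\[
2\operatorname{diam}A_0\ge\zeta(z)-\zeta(p)\ge\E|G|-\epsilon\ge\sqrt t/2 .
\]

Return to $\tau=\lfloor t^{0.8}\rfloor$. Define the grids by
$20M^2b_{n-1}^2=t$, and put
\[
\eta=e^{-M^3},\qquad a_j=\eta^{j+1}\sqrt{b_0}.
\]
Since $n=O(\ln\ln L)$, all the $b_j$ and $a_j^2$ equal $\sqrt t$ up to fixed
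powers of $\ln L$. In particular $b_0\ge\ell$, and we may assume the conclusion
of Lemma~4 for every $t$. Choose times congruent to $t$ modulo $\tau$, with
\[
s_0\in\Big[\frac{b_0^2}{\ln^3L},\frac{2b_0^2}{\ln^3L}\Big],\qquad
s_j\in\big(20M^2b_{j-1}^2-\tau,\ 20M^2b_{j-1}^2\big]\quad(1\le j\le n).
\]
Then $s_n=t$, and $(s_{j+1}-s_j)/b_j^2$ lies in $[19M^2,20M^2]$. Also
$s_0\ge t^{0.999}$, so the induction hypothesis gives $\dist(A_s,B_s)\ge w$ for
$s_0\le s<t$. We prove by induction on $j$ that
\begin{equation}\label{level}
\Psi(q-p)\ge a_j\quad\text{for all $q\in B_{s_j}$ and all $p\in A_{s_j}$ lying
in a good level-$j$ cell.}
\end{equation}

Suppose that \eqref{level} fails for $j=0$, so that $|q-p|\le b_0$. By (T1)
over the time interval $[0,s_0]$, both $A_0$ and $B_0$ come within $2b_0$ of
the center of the cell containing $p$. Both have diameter greater than $2b_1$,
and they are distinct clusters. The cell is therefore bad, a contradiction.

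To pass from $j$ to $j+1$, fix a good level-$(j+1)$ cell. Put the origin at its
center, measure lengths in units of $b_j$, and set $u=(s-s_j)/b_j^2$. In every
second vertical band choose a line $x=x_i$ that runs between two columns with
no bad cell. Continue the sequence $x_i$ arbitrarily to the whole axis, keeping
all spacings between $M$ and $3M$. Let
\[
\beta(x)=\max(1-x^2,0)^5,\qquad f(x)=\sum_i\beta(x-x_i).
\]
Let $P$ be the convolution of $\beta/\!\int\!\beta$ with the function that
equals $\frac12(x-x_i)(x-x_{i+1})$ on each interval $[x_i,x_{i+1}]$. We have
$\beta''=10(1-x^2)^3(9x^2-1)$ on $[-1,1]$ and $\int\beta>0.7$. It follows that
\begin{equation}\label{fP}
0\le f\le1,\qquad f''\ge-13f,\qquad -\tfrac98M^2\le P\le0,\qquad P''\ge1-5Mf .
\end{equation}
Define $\tilde f(y)$ and $\tilde P(y)$ in the same way from the horizontal
bands. Our barrier is $\rho=\frac12a_j(\rho_1-\rho_2)$, where
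\[
\rho_1=e^{-7u}(f+\tilde f)+\eta\,(P+\tilde P+u/4),\qquad
\rho_2=4e^{u-R}(\cosh x+\cosh y).
\]
The first term of $\rho_1$ records the wide gaps along the chosen lines. The
second spreads them into the rectangles between the lines, and $\rho_2$
localizes the construction.

For $u\le20M^2$ and large $M$ we have $5M\eta\le e^{-7u}$. By \eqref{sigma} and
\eqref{fP},
\[
\tfrac12\tr(\Sigma\nabla^2\rho_1)
\ge-\tfrac12(13e^{-7u}+5M\eta)(f+\tilde f)+\eta/4\ge\partial_u\rho_1 .
\]
Also $\frac12\tr(\Sigma\nabla^2\rho_2)\le\rho_2=\partial_u\rho_2$. This proves
(B1). Near $\{\rho>0\}$, the relevant derivatives of $\rho_1-\rho_2$ are
bounded by an absolute constant. Since $a_j\le\eta\sqrt{b_0}$ and
$b_j\ge b_0\gg w$, (B2) follows.

At $u=0$ we have $\rho\le a_j$. Furthermore, $\rho>0$ only where $|x|,|y|<R$
and $f+\tilde f>0$, and such points lie in good level-$j$ cells. So
\eqref{level} provides the initial inequality of Lemma~3. At time $s_{j+1}$ we
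have $u\ge19M^2$, and in the fixed cell $|x|,|y|\le R/2$. There
\[
\rho_1-\rho_2\ge2\eta M^2-8e^{20M^2-R/2}\ge4\eta .
\]
Lemma~3 gives $\Psi(q-p)\ge2\eta a_j-t^{1/5}\ge a_{j+1}$, which is
\eqref{level} at level $j+1$.

Every level-$n$ cell that meets $S$ is good. Hence
$\dist(A_t,B_t)\ge a_n^2/2\ge t^{0.499}$, which completes the induction on $t$.

By (T1) with $\tau=\ell$, distinct sets also stay at distance at least $3$
between integer times. No spin update then involves two of them, so their union
evolves as the full system does.
\eop

It remains to turn a wide plus corridor into a straight one.

\medskip\noindent\emph{Proof of the proposition.}
Suppose that the modified initial state has a horizontal plus crossing. Then
the upper and lower frozen regions belong to different minus clusters. At time
$t_1$ the descendants of distinct clusters are at least $d=L^{0.997}$ apart.
Tile $S$ by rectangles with sides between $d/20$ and $d/10$, and call a tile
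\emph{blocked} if it is within $d/10$ of a minus spin. Touching blocked tiles
are blocked by the same cluster, so no chain of them joins the two frozen
regions. By planar duality, a chain of unblocked tiles joins the two walls. It
contains a self-avoiding path $\Gamma$ that meets the first and last columns
only at its ends. This path is at distance at least $d/10$ from all minus
spins, and its length is $N=O(L^2/d)=O(L^{1.003})$.

From time $t_1$ on, let $\Gamma$ evolve independently of the spins. Each pair
of consecutive steps is exchanged at rate $\frac12$, which flips a corner when
the steps are perpendicular. Any loop that forms is erased, and a vertical step
that reaches either end is dropped. Tag a vertical step, with $i$ steps before
it and $j$ after it. The exchanges give the product $ij$ a drift of $-1$, and
deletions only decrease it. The step therefore has mean lifetime at most
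$N^2/4$, from any state of the path. By the Markov property, with overwhelming
probability all vertical steps disappear within a time $N^2\ln^2L\le L^{2.01}$.
The path is then a straight row.

The path is also tame with overwhelming probability. The proof of Lemma~1
applies once $\Gamma$ is coupled with the droplet $U$ so that they stay
disjoint in $S'$. Suppose that an exchange would move the path onto a site
$z\in U$. Then $z$ has two perpendicular neighbors on the path, so it is a
convex corner of $U$, and the exchange is unique. Drive this exchange with the
down clock of $z$. Suppose instead that a concave corner $z$ of $U$ lies on the
path. By \eqref{fat}, $z$ is not an endpoint, so the path turns at $z$. Drive
that exchange, which moves the path away from $U$, with the up clock of $z$.
All other exchanges use independent clocks. Both processes have the correct
laws, and they remain disjoint.

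Now apply the corollary, with $t=L^{2.01}$, to $\Gamma$ and the full minus set.
This is allowed because $d/10\ge t^{0.495}$. When $\Gamma$ has become straight,
it is still at distance at least $d/20$ from every minus spin. The rows next to
it are entirely plus.
\eop

With periodic boundaries, the same argument determines the fate of every
initial topology other than a tilted one. Take the sides of the torus to be
multiples of the periods of the brick pattern. Suppose that the plus spins
contain a closed path that winds once horizontally and not vertically. Unroll
the torus vertically into a cylinder, with the bricks and clocks repeated
periodically, and replace unfolding by periodic extension. There is now no
modified region and no wall. Lemmas~1--5 hold as before for the minus clusters
of the cylinder, because they use independence only inside windows of size
$o(L)$.

Each of these clusters lies between two translates of the plus path, so it
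projects injectively onto the torus. A cluster of height greater than $L\ln L$
would therefore produce $c\ln L$ disjoint minus paths of diameter $cL$ on the
torus. By the Russo-Seymour-Welsh and van den Berg-Kesten
inequalities~\cite{Grimmett}, this has probability $o(1)$. A band of height
$2L\ln L$ thus contains an unblocked circuit $\Gamma$ of length
$O(L^{1.003}\ln L)$. When the evolving circuit touches itself, we keep the part
that winds around the cylinder. Its upward and downward steps are equal in
number. Tag one of each, and let $i$ and $j$ count the steps on the two arcs
between them. The exchanges give $ij$ a drift of $-2$, so the circuit
straightens within the same time $L^{2.01}$, and plus rows appear.

Consequently, with probability tending to one, a cluster of cross topology
leads to the ground state of its sign. Clusters that wind along a single axis
lead to stripes along that axis. For the square torus, Pinson's conformal field
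theory formula~\cite{Pinson} assigns probability $0.3388\ldots$ to the latter
case and about $0.042$ to tilted windings~\cite{BKR,OKR}. We do not prove these
two values, nor do we determine the final state reached from a tilted winding.

In summary, the preservation of topology that underlies the BKR formula is a
theorem for the square-lattice Ising dynamics, once the initial mosaic is made
of blocks of at least polylogarithmic size. With free boundaries this fixes the
freezing probabilities exactly, for all aspect ratios and for both Glauber and
Metropolis rates. Gaps between distinct domains grow almost as fast as the
coarsening length, so the domains do not merge while the fate of the system is
being decided.

The quench from independent spins remains open. In that case the initial
clusters are subcritical, and simulations indicate that the spanning topology
keeps changing for a time that grows with $L$~\cite{BCCP}. A proof there must
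also show that these early reconnections produce a mosaic in the universality
class of percolation.

\end{document}
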